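# Buy-at-Bulk Network Design with Protection — Beyond a Single Fault

Claude

*Autonomous unpublished manuscript*

**Abstract.** In buy-at-bulk network design with protection, every demand must be routed on several disjoint paths, and the cost of an edge is a subadditive function of its traffic. Polylogarithmic approximations are known for one path per demand and, since recently, for two. We give a randomized polynomial-time $(k\log n)^{O(1)}$-approximation algorithm for $k$ vertex-disjoint or edge-disjoint paths, where $k$ is part of the input. Terminal pairs and demands are arbitrary, and every edge may have its own cost function. The algorithm rounds the natural flow relaxation. The same rounding yields bicriteria approximations for length-constrained survivable network design, including non-uniform failures of vertices and edges.

## 1 Introduction

The *Buy-at-Bulk* problem asks for a cheapest way to route demands through an undirected graph when capacity is subject to economies of scale. Its solutions concentrate traffic on few links, so one failure can disconnect many demands. Antonakopoulos, Chekuri, Shepherd and Zhang [4] therefore proposed to reserve disjoint paths for every demand. We study this problem for any number of paths. Unless stated otherwise, *disjoint* means internally vertex-disjoint.

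> *Protected Buy-at-Bulk (PBB)*
>
> **Instance:** undirected graph $G=(V,E)$, monotone subadditive functions $\varphi_e$ with $\varphi_e(0)=0$ for $e\in E$, and pairs $(s_i,t_i)$ with demands $d_i>0$ and requirements $1\le k_i\le k$, for $1\le i\le h$.
>
> **Task:** Find $k_i$ disjoint $s_i$-$t_i$ paths for every $i$, minimizing $\sum_e\varphi_e(z_e)$, where $z_e$ is the total demand of the pairs using $e$.

We also consider the variant with an explicit length bound for each pair.

> *Length-Constrained Survivable Network (LSN)*
>
> **Instance:** undirected graph with edge costs $c\ge0$ and lengths $\ell\ge0$, and pairs $(s_i,t_i)$ with requirements $1\le k_i\le k$ and bounds $L_i$.
>
> **Task:** Find a minimum-cost edge set that contains, for every $i$, $k_i$ disjoint $s_i$-$t_i$ paths of total length at most $L_i$.

### 1.1 Results

Our main result is a $(k\log n)^{O(1)}$-approximation algorithm for PBB and for its edge-disjoint variant, where $n$ bounds the number of vertices, edges and pairs (Theorem 11). The ratio does not depend on the size of the demands. To our knowledge, no polylogarithmic ratio was known for any $k\ge3$, in either variant. The exponents are large, and we have not optimized them.

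Some dependence on $k$ is necessary. PBB contains vertex-connectivity survivable network design, which for unbounded $k$ has no polylogarithmic approximation unless NP has quasi-polynomial algorithms [20].

For LSN we lose a factor $(k\log n)^{O(1)}$ in cost and in length. The same holds if each pair specifies a set of at most $k$ vertices and edges that a short path must avoid (Theorem 12).

Our use of capacities resembles the work of Adjiashvili, Hommelsheim, Mühlenthaler and Schaudt [1] on a single pair with *safe* and *vulnerable* edges. They encode faults by capacities. Vulnerable edges receive less capacity than safe ones, so that a routing which respects the capacities survives the failures. Their $k$-approximation also splits a solution at its heavily used edges and treats the pieces separately.

In PBB every vertex may fail, and we declare a random set of vertices safe. We split each flow at its heavily used vertices and reroute the pieces through one system of short paths, shared by all pairs. The capacities ensure that any $k$ failures are unlikely to hit even one rerouted piece.

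### 1.2 Related Work

For $k=1$, Awerbuch and Azar [5] gave a polylogarithmic ratio in the *uniform* case, where all $\varphi_e$ are multiples of one function. Chekuri, Hajiaghayi, Kortsarz and Salavatipour [8] did so in general. A constant ratio is unlikely [3].

For $k=2$, the algorithm of [4] handles a single cable type, and Gupta, Krishnaswamy and Ravi [17] treated the uniform edge-disjoint case. The closest result to ours is due to Chekuri and Jain [10], who obtained a polylogarithmic ratio for two vertex-disjoint paths and general cost functions. For larger fixed $k$ and a single sink, Chekuri and Korula [11] obtained the ratio $2^{O(\sqrt{\log h})}$.

Chekuri and Jain [9] rounded the flow relaxation for $k=1$ using hop-constrained oblivious routing. They also designed networks that retain short paths after edge failures, for a single source and any fixed number of failures, and for arbitrary pairs and one failure. Theorem 12 covers arbitrary pairs and any fixed number of vertex or edge failures. Its explicit failure sets follow the bulk-robust model of [2].

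Several of our tools come from earlier work.

- Chen, Laekhanukit, Liao and Zhang [12] lower the capacities of purchased edges before computing a congestion-preserving tree embedding. Räcke [21] obtains such embeddings from low-stretch ones by multiplicative weights.
- Mixing two metrics and excluding a random part of the graph is due to Haeupler, Hershkowitz and Zuzic [18], and was applied to congestion in [16].
- Lemma 1 is a node-weighted form of Bartal's ball carving [6], with the halving rule of decremental decompositions [7]. Choosing leaders by a random order goes back to least-element lists [14].
- Random sets of unfailing vertices were used by Chuzhoy and Khanna [13].
- Retaining few neighbors of each component is familiar from vertex-failure oracles [15].

Oblivious routing with vertex capacities has a polynomial lower bound [19], so the tree-embedding approach does not extend directly to vertex failures. Our path system instead gives each cluster several exits, and lets the path being rerouted choose among them.

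### 1.3 Notation

Parallel edges are allowed. We view $G$ as a bipartite graph on the *node* set $N=V\cup E$, in which each edge is adjacent to its two ends. The weight of a path includes its first and last node. Lengths are non-negative integers, and vertices have length zero.

Let $n\ge\max\{|V|+|E|+h,\ k\}$ be at least a sufficiently large constant, and put
$$\lambda=\lceil\log_2 n\rceil+2,\qquad J=13\lambda,\qquad \alpha=900J\lambda^3 .$$
Statements marked $(\ast)$ are proved in the appendix.

### 1.4 Organization

Section 2 constructs the path system. Section 3 uses it to round fractional solutions. Section 4 derives the approximation algorithms, and Section 5 lists open problems.

## 2 Path Systems

### 2.1 Clusters for All Length Scales

We need decompositions for many length bounds at once. Making them nested keeps our ratio independent of the number of bounds.

**Lemma 1 $(\ast)$.** *Given node weights $w_1\ge\dots\ge w_q\ge0$, one can sample in polynomial time node sets $S_1\supseteq\dots\supseteq S_q$ such that $\Pr[z\in S_i]\le\lambda w_i(z)$, and any two nodes (possibly equal) in one component of $G-S_i$ are joined in $G$ by a path of $w_i$-weight at most $2\lambda$.*

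Fix a finite set of positive numbers, called *scales*.

**Definition 2.** A *hierarchy* consists of a rank function $r:N\to\{1,\dots,J\}$ and, for every scale $R$, a set $X_R\subseteq E$ of *excluded* edges, where $X_R$ shrinks as $R$ grows. A *$j$-cluster* at scale $R$ is a component of the subgraph induced by $\{z\notin X_R: r(z)\le j\}$. Clusters on different levels $j$ are considered distinct. For $j<J$, the *parent* of a $j$-cluster is the $(j+1)$-cluster containing it. The *home* of a node $z\notin X_R$ is its $r(z)$-cluster.

A node is *adjacent* to a cluster if it lies outside it and has a neighbor in it. If a non-excluded node $z$ is adjacent to a $j$-cluster $C$, then $r(z)>j$ and the home of $z$ contains $C$.

**Lemma 3 $(\ast)$.** *Given $y:N\to[1,\infty)$ with $y(N)\le2^J$, one can sample in polynomial time a hierarchy such that*

1. *$\Pr[e\in X_R]\le\ell_e/R$;*
2. *$\mathbb E[2^{r(z)}]\le6J\lambda\, y_z$;*
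3. *any two nodes of a $j$-cluster at scale $R$ are joined in $G$ by an efficiently computable path $P$ with $y(P)\le2\lambda2^j$ and $\ell(P)\le4J\lambda^2R$.*

### 2.2 Links, Up-Paths and Exits

Let $P_j(a,b)$ be the path from Lemma 3 for the smallest scale at which $a$ and $b$ share a $j$-cluster. It satisfies the same bounds at all larger scales. Order $N$ uniformly at random, and call the first node of each cluster its *leader*.

**Definition 4.** For an integer $K\ge1$, the *path system* consists of the hierarchy and the following paths at every scale.

- The *link* of a vertex $v$ is $P_{r(v)}(v,p)$, where $p$ is the leader of its home.
- The *up-path* of a $j$-cluster with leader $p$, for $j<J$, is $P_{j+1}(p,p')$, where $p'$ is the leader of its parent.
- Let $C$ be a $j$-cluster with leader $p$, and let $i>j$. List the vertices of rank $i$ adjacent to $C$ by the first scale at which they are adjacent to the $j$-cluster of $p$, breaking ties in a fixed order. The first $K$ of them, or all if there are fewer, are the *exits of rank $i$*. The *exit path* to an exit $v$ is $P_j(p,e)$, where $e$ is a fixed neighbor of $v$ in the $j$-cluster of $p$ at that first scale.

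We identify links and up-paths by their triples $(j,a,b)$, and exit paths by $(j,p,v)$. Ranks do not depend on the scale, so a vertex adjacent to the $j$-cluster of $p$ remains adjacent as the scale grows. Hence each pair $(j,p)$ has at most $KJ$ exit paths over all scales together.

Let $\partial C$ be the set of non-excluded *edges* adjacent to $C$. The *support* of a $j$-cluster is
$$\operatorname{supp}C=\partial C\cup\{z\in C:r(z)=j\}.$$
We collect paths over all scales as follows. For a vertex $z$, let $\mathcal A_z$ be the set of its links. For an edge $z$, let $\mathcal A_z$ be the set of up-paths of clusters $C$ with $z\in\partial C$. For any node $z$, let $\mathcal B_z$ be the set of exit paths of clusters $C$ with $z\in\operatorname{supp}C$. Given node capacities $u$, define
$$\operatorname{load}(a)=\sum_{z\in N}u_z\Big(|\{P\in\mathcal A_z:a\in P\}|+\frac{|\{P\in\mathcal B_z:a\in P\}|}{KJ}\Big),$$
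and write $\operatorname{load}(F)=\sum_{a\in F}\operatorname{load}(a)$.

**Lemma 5 $(\ast)$.** *Given $K$ and $u\in[n^{-8},n^2]^N$, one can sample in polynomial time a path system in which $\Pr[e\in X_R]\le\ell_e/R$, every path at scale $R$ has length at most $4J\lambda^2R$, and $\mathbb E[\operatorname{load}(a)]\le\alpha u_a$ for every node $a$.*

Since $\alpha$ does not depend on $K$, we may choose $K$ much larger than $k\alpha$.

## 3 Fault-Tolerant Rounding

### 3.1 The Algorithm

Set
$$M=24k^2\lambda,\quad K=100kM\alpha J^2,\quad \eta=\frac1{K^2},\quad \theta=\frac{\eta^2}{16Jk},\quad \beta=16J^2K\lambda^2,\quad\gamma=2K^6 .$$
Then $K=O(k^3\log^7n)$, and $K\le n^4$ because $n$ is large. The scales are consecutive powers of two. They start at the largest one below $1/\beta$, denoted $R_{\min}$, and end at the first one that is at least $K\ell(E)$. Their number is polynomial in the input size.

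> **Algorithm 1: Rounding $x\in[0,1]^E$**
>
> 1. Delete all edges with $x_e<1/(2n)$. Let $H$ be the set of remaining edges with $x_e\ge\eta/2$.
> 2. Perform $M$ independent *rounds* of the following steps.
>    - Declare each vertex *safe* independently with probability $1/(2k)$.
>    - Set $u_v=2k$ for safe vertices, $u_v=\eta$ for other vertices, and $u_e=\min\{2x_e,\eta\}$ for edges.
>    - Sample a path system by Lemma 5, and add to $H$ every edge of load at least $\theta/(KJ)$.
> 3. Return $H$.

**Theorem 6.** *Algorithm 1 runs in polynomial time, and $\Pr[e\in H]\le\gamma x_e$ for every edge $e$.*

*Let $\mathcal P$ be a random non-empty family of at most $k$ disjoint $s$-$t$ paths, independent of the algorithm. Suppose that it uses each edge $e$ with probability at most $x_e$ and has expected total length $L$. Then there is a random set $H'\subseteq H$ with $\ell(H')\le\gamma L$ and the following property. If $F\subseteq N$, $|F|\le k$, and some path of $\mathcal P$ always avoids $F$, then $(V,H')-F$ contains an $s$-$t$ path with probability at least $1/2$.*

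The set $H'$ does not depend on $F$. This will give us short disjoint paths, which is more than a short path for each failure set. We construct $H'$ only for the analysis.

### 3.2 Ears and Detours

With probability at least $1/2$, the family $\mathcal P$ uses no deleted edge. We replace its distribution by the conditional one, and let $f_z$ be the probability that it contains the node $z$. Then $f_e\le2x_e$ and $\sum_ef_e\ell_e\le2L$.

A vertex $v$ is an *anchor* if $f_v\ge\eta$. In particular, $s$ and $t$ are anchors. An edge $e$ is *heavy* if $f_e\ge\eta$. Heavy edges belong to $H$ and join two anchors. Split the paths of $\mathcal P$ at all anchors, and call the pieces other than heavy edges *ears*. An inner node $z$ of an ear satisfies $f_z<\eta$, hence $f_z\le u_z$, and lies on no other ear. Therefore, in every round and for every fixed $Z\subseteq N$,
$$\mathbb E\big[\text{number of ears with an inner node in }Z\big]\le\min\{f(Z),u(Z)\}.\tag{1}$$

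In the rest of this subsection we fix one round, its safe vertices, its path system and a scale $R$.

A cluster $C$ is *thin* if $u(\partial C)<\theta$. For a vertex $v$ adjacent to $C$, let $\psi(C,v)$ be the sum of $f_e$ over the edges $e\in C$ incident to $v$, and let $\psi(C)=\sum_v\psi(C,v)$. Every thin cluster with $\psi(C)\ge\eta/4$ picks an *escape vertex*, taking $v$ with probability $\psi(C,v)/\psi(C)$, independently of $\mathcal P$. Expectations in this subsection are over $\mathcal P$ and these choices.

An ear $Q$ is *eligible* if both its ends are safe. An eligible ear *fails* if it meets $X_R$. Otherwise we place one token on the home of each end. While the tokens occupy different clusters, we select a token on the lower level, or either one in case of a tie. Let $C$ be its cluster.

1. Suppose $Q\not\subseteq C$. Let $z$ be the first node of $Q$ outside $C$, seen from the token's end.
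   - (a) If $z$ is a vertex, the token *jumps through $z$* to the home of $z$.
   - (b) If $z$ is an edge and $C$ is not thin, the token *steps* to the parent of $C$.
   - (c) If $z$ is an edge and $C$ is thin, the token jumps through the escape vertex of $C$ to the home of that vertex. If there is no escape vertex, the ear *fails*.
2. Suppose $Q\subseteq C$. Then the other token has earlier jumped by rule 1(c) through a vertex $v$ adjacent to $C$. The selected token also jumps through $v$.

Every move raises the level of a token, and a token's cluster always contains its end of $Q$. As $Q$ lies in one $J$-cluster, the tokens meet after at most $2(J-1)$ moves, unless the ear fails.

Let us justify the assertion in rule 2. Let $j$ be the level of $C$. The other token started on a level at most $j$ and is now above level $j$. It never moved away from level $j$, since at that moment both tokens would have occupied $C$. So it jumped from a subcluster of $C$ through a vertex $v$ of rank greater than $j$, and $v$ is adjacent to $C$. This jump did not use rule 1(a), because $v\notin Q$. It did not use rule 2, because the selected token has not jumped through $v$. Hence it used rule 1(c).

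If the tokens meet, the *detour* of $Q$ is the union of

- the links of the two ends of $Q$;
- the up-path of $C$, for every step out of a cluster $C$;
- the exit paths and links of all exits of $C$ of rank $r(v)$, for every jump out of a cluster $C$ through a vertex $v$.

Now let $F\subseteq N$. A vertex is *spoiled* if its link meets $F$. In particular, vertices of $F$ are spoiled. An ear is *damaged* if one of its tokens starts from or jumps through a spoiled vertex, steps along an up-path meeting $F$, or visits a cluster that has an exit path meeting $F$.

**Lemma 7.** *Every detour has length at most $\beta R$, and its edges belong to $H$. If $\operatorname{load}(F)<K\eta$ and the ear is not damaged, then its detour contains a path between its ends that avoids $F$.*

*Proof.* A detour consists of at most $4JK$ paths, each of length at most $4J\lambda^2R$. This gives the length bound.

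Nodes on links have load at least $\eta$, and nodes on up-paths of non-thin clusters have load at least $\theta$. A visited cluster $C$ is the home of a vertex or the parent of a non-thin cluster $C'$. In the second case $\partial C'\subseteq\operatorname{supp}C$, so in both cases $u(\operatorname{supp}C)\ge\theta$. Nodes on the exit paths of $C$ thus have load at least $\theta/(KJ)$. Hence all edges of the detour are in $H$.

Each spoiled vertex contributes at least $\eta$ to $\operatorname{load}(F)$, so fewer than $K$ vertices are spoiled. Consider a jump out of $C$ through $v$. Either the unspoiled vertex $v$ is an exit of $C$, or $C$ has $K$ exits of rank $r(v)$. In both cases some exit $v'$ of that rank is unspoiled. It has the same home as $v$. The exit path to $v'$, followed by the link of $v'$, joins the leaders of $C$ and of this home while avoiding $F$. The initial links and the up-paths used also avoid $F$. So both ends of the ear are connected, avoiding $F$, to the leader of the cluster where the tokens meet. ∎

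The next two lemmas count the ears for which rerouting goes wrong. Neither bound depends on the total number of ears.

**Lemma 8 $(\ast)$.** *The expected number of eligible ears that fail is at most $3Jf(X_R)+J\theta$.*

**Lemma 9 $(\ast)$.** *The expected number of damaged ears is at most $4KJ\operatorname{load}(F)$.*

### 3.3 Combining the Scales

*Proof of Theorem 6.* All capacities lie in $[n^{-8},n^2]$, so Lemma 5 applies. By Markov's inequality,
$$\Pr[e\in H]\le\frac{2x_e}{\eta}+M\cdot\frac{2\alpha x_eKJ}{\theta}\le(2K^2+K^6)x_e\le\gamma x_e .$$

Let $R_0$ be the largest scale not exceeding $\max\{L/n,R_{\min}\}$. Let $R_i=2^iR_0$, and let $R_q$ be the smallest scale that is at least $KL$. Then $R_q/R_0\le4Kn$, so $q+1\le J$. In every round, give each eligible ear its detour at the first of the scales $R_0,\dots,R_q$ at which it does not fail, if there is one. Let $H''$ consist of the heavy edges of $\mathcal P$ and the edges of all these detours.

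**Claim 1.** *$\mathbb E[\ell(H'')]\le(2+14M\beta J^2)L\le\gamma L/8$.*

*Proof.* Heavy edges contribute at most $2L$. Fix a round. By Lemmas 5 and 8, the expected number of ears failing at scale $R$ is at most
$$6JL/R+J\theta.\tag{2}$$
There are at most $n$ detours at scale $R_0$. If $R_0\le L/n$, their total length is at most $\beta L$. Otherwise $R_0=R_{\min}$, and each has length less than one, hence zero.

An ear with a detour at scale $R_i$, $i\ge1$, has failed at scale $R_{i-1}<KL$. By (2), these detours have expected total length at most
$$2\beta R_{i-1}\,(6JL/R_{i-1}+J\theta)\le14\beta JL.$$
Summing over scales and rounds proves the claim. ∎

Put $H'=H''$ if $\ell(H'')\le\gamma L$, and $H'=\emptyset$ otherwise. Fix $F$ as in the theorem, and call a round *useful* if no vertex of $F$ is safe in it. Given the safe vertices of a useful round, $\mathbb E[\operatorname{load}(F)]\le k\alpha\eta$. We bound the probabilities of five events.

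1. *$H'\ne H''$.* The probability is at most $1/8$ by Claim 1.
2. *Some two vertices outside $F$ are never both safe in a useful round.* A round serves a given pair with probability at least $1/(8k^2)$. So the probability is at most $n^2e^{-3\lambda}\le1/n$.
3. *Some useful round has $\operatorname{load}(F)\ge K\eta$.* The probability is at most $Mk\alpha/K\le1/100$.
4. *In some round, an eligible ear fails at scale $R_q$.* By (2), the probability is at most $7MJ/K\le7/100$.
5. *In some useful round, an ear is damaged at one of $R_0,\dots,R_q$.* By Lemma 9, the probability is at most $MJ\cdot4KJ\cdot k\alpha\eta=4/100$.

With probability at least $1/2$ none of these occurs. In that case, take a path of $\mathcal P$ that avoids $F$. Its heavy edges lie in $H'$. Each of its ears is eligible in some useful round, where it receives a detour and is not damaged. By Lemma 7 the ends of that ear are connected in $(V,H')-F$. Hence so are $s$ and $t$. ∎

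## 4 Integrality Gap and Approximation Algorithms

An instance of PBB is *two-cost* if $\varphi_e(z)=c_e+\ell_ez$ for $z>0$. The following reductions are standard.

**Proposition 10 $(\ast)$.** *PBB and its edge-disjoint variant reduce to two-cost PBB, losing a factor of at most $3$ and increasing $n$ polynomially.*

For a two-cost instance, consider the linear program
$$\min\ \sum_ec_ex_e+\sum_id_i\sum_e\ell_ef^i_e .$$
Here $x\in[0,1]^E$, and $f^i$ is an $s_i$-$t_i$ flow of value $k_i$. It sends $f^i_e\le x_e$ through each edge $e$, counting both directions, and at most one unit through each vertex other than $s_i$ and $t_i$. This is a relaxation of polynomial size.

**Theorem 11.** *PBB and its edge-disjoint variant admit a randomized polynomial-time $O(k^{19}\log^{43}n)$-approximation algorithm. The same bound holds for the integrality gap of the relaxation.*

*Proof.* By Proposition 10 we may assume a two-cost instance. Solve the relaxation and put $L_i=\sum_e\ell_ef^i_e$. By flow integrality, $f^i$ is a convex combination of integral flows with unit node capacities. Discarding cycles gives a random family $\mathcal P_i$ of $k_i$ disjoint paths. It uses each edge $e$ with probability at most $x_e$ and has expected length at most $L_i$.

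Run Algorithm 1 independently $\tau=(k+1)\lambda$ times, and let $H^*$ be the union of the outputs. For each pair $i$, apply Theorem 6 to every run, with independent copies of $\mathcal P_i$. Let $H_i\subseteq H^*$ be the union of the resulting sets $H'$. Then $\ell(H_i)\le\tau\gamma L_i$.

A set $F\subseteq N\setminus\{s_i,t_i\}$ with $|F|<k_i$ is always avoided by some path of $\mathcal P_i$. So it separates $s_i$ from $t_i$ in $H_i$ with probability at most $2^{-\tau}$. There are at most $n^k$ choices of $(i,F)$. By Menger's theorem, with probability at least $1-1/n$ every $H_i$ contains $k_i$ disjoint $s_i$-$t_i$ paths. Their total length is at most $\ell(H_i)$.

With probability at least $3/4$ we also have $c(H^*)\le4\tau\gamma\,c(x)$. The algorithm routes each pair on $k_i$ disjoint paths of minimum total length in $H^*$, found by a minimum-cost flow computation. With probability at least $1/2$, this gives a feasible solution of cost at most $4\tau\gamma$ times the value of the relaxation. Finally, $\tau\gamma=O(k^{19}\log^{43}n)$. ∎

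**Theorem 12.** *For each of the following problems, a randomized polynomial-time algorithm finds an edge set of cost at most $(k\log n)^{O(1)}\,\mathrm{OPT}$ that satisfies all requirements with the bounds $L_i$ multiplied by $(k\log n)^{O(1)}$.*

1. *LSN.*
2. *Given $h$ requests $(s_i,t_i,F_i,L_i)$ with $F_i\subseteq V\cup E$ and $|F_i|\le k$, find a cheapest edge set that contains, for every $i$, an $s_i$-$t_i$ path of length at most $L_i$ avoiding $F_i$.*

*Proof.* For LSN, minimize $c(x)$ subject to the constraints above and $\sum_e\ell_ef^i_e\le L_i$. The proof of Theorem 11 applies unchanged.

For the second problem, let $f^i$ instead be a unit flow in $G-F_i$, and let $\mathcal P_i$ be one random path from its decomposition. By Theorem 6, each run serves request $i$ within length $\gamma L_i$ with probability at least $1/2$. So $2\lambda$ runs serve all requests with probability at least $1-1/n$. ∎

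For fixed $k$ we may list all failure sets of size at most $k$ for each pair. This gives the extension of [9] stated in Section 1.2.

## 5 Conclusions and Future Work

We have shown that buy-at-bulk network design admits a polylogarithmic approximation whenever the number of disjoint paths per demand is polylogarithmic. The main remaining task is to reduce the exponents. Without lengths, the ratio $O(k^3\log n)$ is achievable [13], and it would be interesting to approach this bound. Two further questions are whether the edge-disjoint variant admits a polylogarithmic ratio independent of $k$, and whether the rounding can be carried out online.

## A Proofs Omitted from Section 2

*Proof of Lemma 1.* Start with $S=\emptyset$ and process $i=q,\dots,1$. In stage $i$, let $d(a,b)$ be the minimum $w_i$-weight of an $a$-$b$ path in $G$.

Suppose that a component $C$ of $G-S$ contains nodes $a,b$ with $d(a,b)>2\lambda$. The sets $\{z:d(a,z)\le\lambda\}$ and $\{z:d(b,z)\le\lambda\}$ are disjoint, so we may assume that the first contains at most half of $C$. Draw $\rho\in[0,\lambda]$ with density proportional to $e^{-\rho}$, and add to $S$ all $z\in C$ with
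$$d(a,z)-w_i(z)\le\rho<d(a,z).$$
Repeat until no such component remains, and then set $S_i=S$.

Call $z\in C$ *reached* if $d(a,z)-w_i(z)\le\rho$, and *inside* if $d(a,z)\le\rho$. Every neighbor in $C$ of an inside node is reached. Since $a$ is reached, $C$ is connected, and not all of $C$ is inside, each iteration adds a node to $S$. So there are at most $n$ iterations in total. The new component of an inside node consists of inside nodes, and thus has at most half the size of $C$. Hence a node is reached at most $\log_2n+1$ times.

Consider one iteration of stage $i$, and a node $z\in C$ with $p=d(a,z)-w_i(z)\le\lambda$. Conditioned on the past,
$$\Pr[z\text{ is added}]\le\frac{w_i(z)e^{-p}}{1-e^{-\lambda}}=w_i(z)\Big(\Pr[z\text{ is reached}]+\frac1{e^\lambda-1}\Big).$$
If $p>\lambda$, then $z$ is not added. We have $e^\lambda-1\ge n$, and all earlier stages use weights at most $w_i$. Summing over iterations gives $\Pr[z\in S_i]\le(\log_2n+2)\,w_i(z)\le\lambda w_i(z)$. ∎

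*Proof of Lemma 3.* Define
$$w_{j,R}(z)=\frac{y_z}{2^j}+\frac{\ell_z}{2J\lambda R}\quad(1\le j<J),\qquad w_{J,R}(z)=\frac{\ell_z}{2J\lambda R}.$$
For each $j$, Lemma 1 gives sets $S_{j,R}$ that shrink as $R$ grows. Call $z$ *short* at $(j,R)$ if $j<J$ and the second term of $w_{j,R}(z)$ is at most the first. Otherwise call it *long*.

Let $X_R$ consist of the nodes that, for some $j$, belong to $S_{j,R}$ and are long at $(j,R)$. These sets shrink as $R$ grows, and they contain no node of length zero. A long node has weight at most $\ell_z/(J\lambda R)$, so a union bound over $j$ proves property 1.

Let $r(z)=j+1$ for the largest $j$ such that, at some scale $R$, the node $z$ belongs to $S_{j,R}$ and is short at $(j,R)$. If there is no such $j$, let $r(z)=1$. For fixed $j$, this event implies $z\in S_{j,R^*}$, where $R^*$ is the smallest scale at which $z$ is short. Its probability is therefore at most $2\lambda y_z/2^j$. Hence $\mathbb E[2^{r(z)}]\le2+4J\lambda y_z\le6J\lambda y_z$, which is property 2.

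If $z\notin X_R$ and $r(z)\le j$, then $z\notin S_{j,R}$. So every $j$-cluster lies in a component of $G-S_{j,R}$, and a $w_{j,R}$-shortest simple path $P$ between two of its nodes has weight at most $2\lambda$. This gives property 3, where for $j=J$ we use $y(P)\le y(N)\le2^J$. ∎

*Proof of Lemma 5.* We first bound a weighted sum of the loads.

**Claim 1.** *The path system obtained from Lemma 3 with weights $y$ satisfies $\mathbb E\big[\sum_ay_a\operatorname{load}(a)\big]\le\frac\alpha5\sum_zu_zy_z$.*

*Proof.* Condition on the hierarchy. For a fixed node and level, the clusters containing the node form an increasing chain over the scales. The expected number of distinct leaders in this chain is at most $1+\frac12+\dots+\frac1n\le\lambda$. The expected number of distinct pairs of leaders on two consecutive levels is thus at most $2\lambda$.

Fix $z$ and write $r=r(z)$. If $z$ is a vertex, its links have expected total $y$-weight at most $2\lambda^22^r$. If $z$ is an edge, every cluster $C$ with $z\in\partial C$ has level below $r$ and contains one of its two ends. The paths in $\mathcal A_z$ then have expected total weight at most
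$$2\sum_{j<r}2\lambda\cdot2\lambda2^{j+1}\le16\lambda^22^r.$$

A cluster with $z$ in its support has level at most $r$, and contains $z$ or, if $z$ is an edge, one of its ends. Each level and leader account for at most $KJ$ exit paths. So the expected total weight of $\mathcal B_z$, divided by $KJ$, is at most
$$3\sum_{j\le r}\lambda\cdot2\lambda2^j\le12\lambda^22^r.$$

The expected contribution of $z$ is thus at most $30\lambda^22^ru_z$. Property 2 of Lemma 3 bounds its expectation over the hierarchy by $180J\lambda^3u_zy_z$. ∎

The relative load $g_a=\operatorname{load}(a)/u_a$ never exceeds $W=2Jn^{13}$, since $|\mathcal A_z|,|\mathcal B_z|\le Jn^2$. Start with $\omega_a=1$ for all $a$, and perform $T=\lceil W\ln n\rceil$ iterations. In each, put
$$p_a=\frac{\omega_a}{\omega(N)},\qquad y_a=\frac{p_a+1/|N|}{u_a}.$$
After scaling to minimum one, $y$ has total weight at most $n^{12}\le2^J$. Sample a path system for these weights, and multiply each $\omega_a$ by $1+g_a/W$.

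Claim 1 is invariant under scaling $y$, and $\sum_au_ay_a=2$. So in every iteration $\mathbb E[\sum_ap_ag_a]\le2\alpha/5$. Using $2^\xi\le1+\xi\le e^\xi$ on $[0,1]$, and indexing iterations by $i$, we have at the end
$$2^{\sum_ig_a^i/W}\le\omega_a\le\omega(N)\le n\exp\Big(\sum_i\sum_bp^i_bg^i_b/W\Big).$$
Taking logarithms and expectations gives
$$\mathbb E\Big[\frac1T\sum_ig^i_a\Big]\le\frac{1+2\alpha/5}{\ln2}\le\alpha.$$
Return the system of a uniformly random iteration. The exclusion and length bounds hold in every iteration conditioned on the past, so they hold for the output. ∎

## B Proofs Omitted from Section 3

*Proof of Lemma 8.* By (1), the expected number of ears meeting $X_R$ is at most $f(X_R)$. Any other failure occurs at a thin cluster $C$ that contains an anchor and has $\psi(C)<\eta/4$. An ear failing there meets $\partial C$, so the expected number of failures at $C$ is less than $\theta$. At most $J$ such clusters contain $s$.

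Suppose $s\notin C$. With probability at least $\eta$, a path of $\mathcal P$ joins $s$ to a fixed anchor in $C$. It enters $C$ from a vertex, from an edge of $\partial C$, or from an excluded edge. The first event has probability at most $\psi(C)<\eta/4$. Every $e\in\partial C$ has $u_e<\eta$, hence $f_e\le2x_e=u_e$, so the second event has probability less than $\theta$.

The excluded edges adjacent to $C$ therefore have total $f$-value at least $3\eta/4-\theta\ge\theta$. An edge is adjacent to at most two clusters per level, so the clusters not containing $s$ contribute at most $2Jf(X_R)$. The total is at most $(2J+1)f(X_R)+J\theta$. ∎

*Proof of Lemma 9.* We bound the expected number of tokens using each vertex, up-path and cluster. A token jumps through a vertex at most once and visits a cluster at most once.

**Claim 1.** *The expected number of tokens that start from or jump through a vertex $v$ is at most $4u_v$.*

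*Proof.* A token that starts from $v$, or jumps through $v$ by rule 1(a), belongs to an eligible ear containing $v$. If $v$ is not an anchor, (1) bounds the expected number of these ears by $u_v$. If $v$ is an anchor, it is an end of each of them. Then $v$ is safe, and there are at most $2k=u_v$ such ears. This accounts for at most $2u_v$ tokens.

A token using rule 1(c) at a thin cluster $C$ belongs to an ear meeting $\partial C$. The number of such ears has expectation less than $\theta$ and is independent of the escape vertex. Clusters on one level are disjoint, and the edges incident to $v$ have total $f$-value at most $2k$. Hence the expected number of jumps through $v$ by rule 1(c) is at most
$$\sum_C2\theta\,\frac{\psi(C,v)}{\eta/4}\le\frac{16Jk\theta}{\eta}=\eta\le u_v .$$
Every jump through $v$ by rule 2 follows such a jump by the other token of the same ear. These add at most $u_v$. ∎

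A token stepping out of $C$ belongs to an ear meeting $\partial C$. By (1), the expected number of these steps is at most $2u(\partial C)$.

A token arrives at a cluster $C$ through a vertex whose home is $C$, or by a step from a child $C'$. We have $\partial C'\subseteq\operatorname{supp}C$, and each edge is adjacent to at most two children. Together with Claim 1, this shows that the expected number of visits to $C$ is at most $4u(\operatorname{supp}C)$.

The expected number of damaged ears is therefore at most
$$4\sum_{v\text{ spoiled}}u_v\;+\;2\sum_{\substack{C:\text{ its up-path}\\ \text{meets }F}}u(\partial C)\;+\;4\sum_{\substack{C:\text{ an exit path}\\ \text{meets }F}}u(\operatorname{supp}C).$$
At one scale, distinct clusters differ in level or leader, so their paths are counted separately in the definition of the load. The expression is thus at most $4KJ\operatorname{load}(F)$. ∎

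## C Proof Omitted from Section 4

*Proof of Proposition 10.* For the edge-disjoint variant, replace every vertex by $k$ copies and use the first copies as terminals. Replace each edge $e=ab$ by an edge $a_eb_e$ on two new vertices, with cost function $\varphi_e$. Join $a_e$ to all copies of $a$, and $b_e$ to all copies of $b$, by free edges. Edge-disjoint paths lift to disjoint paths, with the $j$-th path using the $j$-th copies of its inner vertices. Conversely, disjoint paths project to edge-disjoint walks. Neither direction increases the cost.

Now let $\mathcal Q$ be the set of powers of two in $\bigcup_i(d_i/2,\ hd_i]$, so $|\mathcal Q|=O(h\log(2h))$. Replace each edge $e=ab$ by a free edge from $a$ to a new vertex $v_e$, followed by parallel edges from $v_e$ to $b$. There is one parallel edge for each $q\in\mathcal Q$, with cost $\varphi_e(q)$ and length $\varphi_e(q)/q$. The vertex $v_e$ ensures that at most one path of each pair uses the gadget.

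For all $z>0$ and $q\in\mathcal Q$,
$$\varphi_e(z)\le\lceil z/q\rceil\varphi_e(q)\le\varphi_e(q)+z\,\varphi_e(q)/q .$$
By subadditivity, a solution of the new instance therefore gives an original solution of no greater cost. Conversely, every positive traffic value $z$ satisfies $q\le z<2q$ for some $q\in\mathcal Q$. The corresponding parallel edge carries this traffic at cost at most $3\varphi_e(q)\le3\varphi_e(z)$. Finally, scale all costs and lengths by a common factor to make the lengths integral. ∎
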